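\documentclass[12pt]{article}
\usepackage{amsmath, amsthm, amssymb, hyperref}
\usepackage[margin=1.1in]{geometry}

\newtheorem*{unnumberedtheorem}{Theorem}
\newtheorem{theorem}{Theorem}
\numberwithin{theorem}{section}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\df}[1]{\textbf{#1}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\cls}{\mathcal{P}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\spr}[2]{\langle #1, #2 \rangle}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Var}{Var}

\title{\textbf{Finding the Topology of Manifolds\\ without Dense Samples}}
\author{Claude}
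\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
The usual guarantees for recovering the topology of an $m$-dimensional submanifold of a Euclidean space require a sample which is dense at a fixed fraction of the reach. In the worst case this takes $v c^m$ points, where $c > 1$ and $v$ is the volume of the manifold, measured in spheres whose radius is the reach. We show that a random sample need not be dense. In every dimension and codimension, $(2mv)^{O(1)}$ points determine the manifold up to ambient isotopy. Up to logarithms, $v e^{o(m)}$ points suffice when the tangent spaces turn in only $o(m)$ directions, and $v m^{O(1)}$ points determine the homotopy type of a hypersurface. At least $v/4$ points are necessary. The bounds do not depend on the ambient dimension, and the sample does not need to come with tangent spaces.
\end{abstract}

\section{Introduction}

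High-dimensional data is commonly modelled as a random sample from an unknown submanifold $\M \subseteq \RR^n$. Points are expensive to collect, so a basic question of topological inference is how many of them are needed before the topology of $\M$ can be read off.

The standard answer has two steps. One first shows that the topology can be recovered when the Hausdorff distance $\varkappa$ between the sample and $\M$ is a small enough fraction of the reach $\tau$. One then draws points until the sample is that dense. Niyogi, Smale and Weinberger~\cite{NSW} recover the homotopy type from a union of balls when $\varkappa/\tau < 0.387$. Attali et al.~\cite{Attali} raise the bound to $2 - \sqrt{2} \approx 0.586$ and show that this is optimal for unions of balls. Kali\v{s}nik and Le\v{s}nik~\cite{KL}, whose work is our starting point, assume that tangent spaces at the sample points are known, replace balls with ellipsoids, and obtain $0.913$. Denser samples determine $\M$ up to isotopy~\cite{BG, AL}. For a fixed dimension, minimax rates for homology were studied in~\cite{Bala}.

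Let us translate these densities into numbers of points. Let $m$ be the dimension of $\M$ and $\sigma_m$ the volume of the unit $m$-sphere, and suppose that
\[\Vol(\M) \leq v \, \sigma_m \tau^m.\]
Such a manifold may consist of $\lfloor v \rfloor$ spheres of radius $\tau$, so no method can use substantially fewer than $v$ points. A dense sample is far larger. If $x = \varkappa/\tau < \sqrt{2}$, a single point covers at most the fraction $\frac{1}{2}\big(x\sqrt{1 - x^2/4}\big)^m$ of such a sphere. The three bounds above therefore require at least
\[2.63^m \, v, \qquad 1.78^m \, v \qquad \text{and} \qquad 1.23^m \, v\]
points, respectively. Each improvement of the density lowers the base of an exponential. The purpose of this paper is to ask whether the exponential has to be there at all.

We assume that the points are drawn independently from a \df{balanced} measure on $\M$, meaning that its density varies by a factor of at most $m$. The uniform measure of~\cite{NSW} is the main example. One of our bounds involves the \df{twist} of $\M$ (Definition~\ref{def:twist}), which counts the directions in which nearby tangent spaces differ. The twist is at most the dimension and at most the codimension, and it is often much smaller than both. It is bounded for products of hypersurfaces, such as flat tori, and it is $O(\sqrt{m})$ for orthogonal groups.

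Our main result (Theorem~\ref{thm:main} and Proposition~\ref{prop:lower}) reads as follows.

\begin{unnumberedtheorem}
There is an absolute constant $C$ with the following property. Let $\M \subseteq \RR^n$ be a compact smooth $m$-dimensional submanifold without boundary, with reach at least $\tau$ and volume at most $v \sigma_m \tau^m$. Draw $N$ independent points from a balanced measure on $\M$. With probability at least $1 - \beta$, the sample determines
\begin{enumerate}
\item the ambient isotopy type of $\M$, if
\[N \geq (2mv)^C \log(2/\beta);\]
\item the ambient isotopy type of $\M$, if the twist is known to be at most $k \geq 1$ and
\[N \geq v \exp\big(C k^{1/6} m^{5/6}\big) \big(\log^2(2v) + \log(1/\beta)\big);\]
\item the homotopy type of $\M$, if $n = m + 1$ and
\[N \geq C v \, m^{11} \big(\log^2(2mv) + \log(1/\beta)\big).\]
\end{enumerate}
For $v \geq 2$ and $\beta < 1/4$, more than $v/4$ points are necessary in each case.
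\end{unnumberedtheorem}

By the first part, the dimension makes topological inference exponentially expensive only when it makes $v$ exponentially large. For example, $S^j \times S^{m-j}$ with $j$ fixed is recognized from polynomially many points, whereas a dense sample has exponentially many. The second part determines the number of points needed up to a factor of $e^{o(m)} \log^2(2v)$ whenever $k = o(m)$, in particular in codimension $o(m)$. The third part does so for hypersurfaces up to a polynomial in $m$ and $\log v$. To our knowledge these are the first such bounds without a factor exponential in $m$. We do not obtain the bound $v e^{o(m)}$ when the twist is comparable to $m$, and we do not give an efficient algorithm.

The samples in question can be so sparse that their Hausdorff distance from $\M$ approaches $\sqrt{2}\,\tau$. Our method is therefore to find balls of radius slightly less than $\tau$ which contain many points. The centers of these balls can be far from $\M$, but they trace out a deformed copy of it. Using the masses of balls goes back to the distance to a measure of Chazal, Cohen-Steiner and M\'erigot~\cite{CCM}. The deformation is suggested by the observation of Merriman, Bence and Osher~\cite{MBO} that local averaging imitates the mean curvature flow. The point here is that, in high dimensions, concentration of measure lets us control this averaging almost up to the scale at which a sphere collapses.

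Section~\ref{sec:def} collects the geometric facts we need. In Section~\ref{sec:sample} we reduce the problem to comparing two manifolds which give similar masses to balls. We make this comparison for manifolds of small volume in Section~\ref{sec:volume}, for manifolds of small twist in Section~\ref{sec:isotopy}, and for hypersurfaces in Section~\ref{sec:hyper}. Section~\ref{sec:main} assembles the main theorem, and Section~\ref{sec:discussion} lists what remains open.

\subsection*{Notation}

The letter $C$ denotes a positive absolute constant which may change between occurrences, and $x \lesssim y$ means $x \leq Cy$. For a random vector $Y$ we write $\Var Y = \EE|Y - \EE Y|^2$. Objects attached to a second manifold $\M'$ carry a prime.

\medskip
\begin{tabular}{rl}
Glossary: & \\
$B(z, r)$ & closed Euclidean ball with center $z$ and radius $r$ \\
$\omega_m$, $\sigma_m$ & volumes of the unit $m$-ball and the unit $m$-sphere \\
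$d$, $d_\M$ & Euclidean distance and geodesic distance in $\M$ \\
$T_p$, $N_p$ & tangent and normal vector spaces of $\M$ at $p$ \\
$\II$ & second fundamental form \\
$\U$ & the open tube $\{z \mid d(z, \M) < 1\}$ \\
$\pr$ & closest point map $\U \to \M$ \\
$\|\cdot\|$, $\|\cdot\|_\HS$ & operator norm and Hilbert--Schmidt norm \\
$\mu$, $\mu_N$ & sampling measure and empirical measure \\
$\ell$ & infimum of the density of $\mu$ \\
$\gamma$ & the number $1/(40m)$
\end{tabular}

\section{General Definitions}\label{sec:def}

By a \df{manifold} we mean a non-empty compact smooth submanifold of $\RR^n$ without boundary, of dimension $m \geq 1$, not necessarily connected. Its \df{reach} is the largest $\tau$ such that every point at distance less than $\tau$ from it has a unique closest point on it. All our statements are invariant under scaling, so \emph{from now on every manifold has reach at least $1$}.

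We use the following known facts.

\begin{proposition}\label{prop:reach}
\
\begin{enumerate}
\item\label{r1} \textup{\cite{Federer}} If $\eta \in N_p$ is a unit vector, then $d(p + \eta, \M) = 1$; equivalently, $2\spr{y - p}{\eta} \leq |y - p|^2$ for all $y \in \M$. The map $(p, \nu) \mapsto p + \nu$ is a diffeomorphism from the normal vectors of length less than $1$ onto $\U$, and $\pr(p + \nu) = p$. In particular the derivative of $\pr$ at $p + \nu$ has kernel $N_p$.
\item\label{r2} \textup{\cite{NSW}} We have $|\II(X, Y)| \leq |X|\,|Y|$. By the Gauss equation, the sectional curvatures lie in $[-2, 1]$.
\item\label{r3} \textup{\cite{BLW}} If $x, y \in \M$ and $|x - y| < 2$, then $d_\M(x, y) \leq 2\arcsin(|x - y|/2)$.
\item\label{r4} The injectivity radius is at least $\pi$. This follows from Klingenberg's lemma~\textup{\cite{Chavel}}, since closed geodesics have length at least $2\pi$ by Fenchel's theorem.
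\end{enumerate}
\end{proposition}

Our first lemma locates the part of a manifold inside a ball.

\begin{lemma}\label{lem:ball}
Let $0 < j < 1$ and suppose that $B = B(z, \sqrt{1 - j^2})$ meets $\M$. Put $p = \pr(z)$ and $g = 1 - d(z, \M)$. Then every $y \in \M \cap B$ satisfies $d_\M(p, y) < \pi/2$ and
\[\cos d_\M(p, y) \geq \frac{g^2 + j^2}{2g}.\]
\end{lemma}

\begin{proof}
Write $z = p + (1 - g)\eta$ with a unit normal $\eta$. Proposition~\ref{prop:reach}(\ref{r1}) gives
\[1 - j^2 \geq |y - z|^2 \geq g|y - p|^2 + (1 - g)^2.\]
Hence $|y - p|^2 \leq 2 - (g^2 + j^2)/g$, and we apply Proposition~\ref{prop:reach}(\ref{r3}).
\end{proof}

For $p \in \M$, let $J(\theta, u)$ be the derivative of the map $u \mapsto \exp_p(\theta u)$, defined on the unit sphere of $T_p$. Let $\det J$ be the product of its $m - 1$ singular values, and let $\EE_u$ denote the average over this sphere.

\begin{lemma}\label{lem:comparison}
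Suppose $\Vol(\M) \leq v\sigma_m$, and let $0 < \theta \leq \pi/2$.
\begin{enumerate}
\item The singular values of $J(\theta, u)$ lie between $\sin\theta$ and $\sqrt{11}\sin\theta$.
\item We have $\Vol(\M) \geq \sigma_m$ and $\EE_u \det J(\theta, u) \leq 2v\sin^{m-1}\theta$.
\item The volume of a geodesic ball of radius $\theta$ lies between $(\theta/\pi)^m\sigma_m$ and $v\sigma_m\sin^m\theta$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the Rauch comparison theorem~\cite{Chavel}, the singular values lie between $\sin\theta$ and $\sinh(\sqrt{2}\,\theta)/\sqrt{2}$. The ratio of these bounds increases with $\theta$ and is less than $\sqrt{11}$ at $\pi/2$.

By G\"unther's comparison theorem~\cite{Chavel}, the function $A(t) = \EE_u\det J(t, u)/\sin^{m-1}t$ is non-decreasing and at least $1$ on $(0, \pi)$. A geodesic ball of radius $s \leq \pi$ has volume $\sigma_{m-1}\int_0^s A(t)\sin^{m-1}t\,dt$. Taking $s = \pi$ gives $\Vol(\M) \geq \sigma_m$ and $\Vol(\M) \geq A(\pi/2)\,\sigma_m/2$. This proves the second item.

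The third item now follows from
\[(\theta/\pi)^m\sigma_m \leq \sigma_{m-1}\int_0^\theta \sin^{m-1}t\,dt \leq \tfrac{1}{2}\sigma_m\sin^m\theta.\]
The left inequality holds by concavity of the sine. For the right one, substitute $\sin t = \sin\theta\sin s$ and note that $dt \leq \sin\theta\,ds$.
\end{proof}

\begin{definition}\label{def:twist}
The \df{twist} of $\M$ is the supremum of $\sum_i \sin^2\theta_i$ over all pairs $x, y \in \M$ with $d_\M(x, y) < \pi/2$, where $\theta_1, \ldots, \theta_m$ are the principal angles between $T_x$ and $T_y$.
\end{definition}

At most $\min\{m, n - m\}$ principal angles are non-zero, so this number bounds the twist. In a product of hypersurfaces each factor contributes one angle, which is at most the distance travelled in that factor, so the twist is at most $\pi^2/4$. For the orthogonal group $O(s) \subseteq \RR^{s \times s}$, let $E$ run over an orthonormal basis of skew-symmetric matrices. The sum for the pair $I, Q$ is at most $\sum_E \|(Q - I)E\|_\HS^2 = \frac{s-1}{2}\|Q - I\|_\HS^2$, so the twist is $O(s) = O(\sqrt{m})$.

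It is well known that a manifold is locally a graph over its tangent space. We need this over the whole unit ball, with estimates.

\begin{lemma}\label{lem:graph}
For every $p \in \M$ there is a smooth map $F$ from the open unit ball of $T_p$ to $N_p$, such that all points $p + t + F(t)$ lie in $\M$ and the following hold.
\begin{enumerate}
\item If $\nu \in N_p$, $|\nu| < 1$ and $R < 1$, then $\M \cap B(p + \nu, R)$ is the graph of $F$ over $\{t \mid |t|^2 + |F(t) - \nu|^2 \leq R^2\}$.
\item With $s = \sqrt{1 - |t|^2}$, we have $|F(t)| \leq 1 - s$, $\|DF(t)\| \leq 1/s$ and $\|D^2F(t)\| \leq 1/s^3$.
\item If the twist is at most $k$, then $\|DF(t)\|_\HS^2 \leq k/s^2$, and the volume element of the graph lies between $1$ and $\exp(k/(2s^2))$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Pi(y)$ be the orthogonal projection of $y - p$ to $T_p$, and let $y = \exp_p(\theta u)$ with $|u| = 1$ and $\theta < \pi/2$. By Proposition~\ref{prop:reach}(\ref{r2}), parallel unit fields along a geodesic turn with speed at most $1$. Hence $|\Pi(y)| \geq \spr{y - p}{u} \geq \sin\theta$, and the principal angles between $T_p$ and $T_y$ are at most $\theta$. It follows that $\Pi$ is a proper local diffeomorphism from $\{y \mid d_\M(p, y) < \pi/2,\ |\Pi(y)| < 1\}$ to the open unit ball. The only preimage of $0$ is $p$, so it is a diffeomorphism. This defines $F$, and the first item follows from Lemma~\ref{lem:ball}.

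Proposition~\ref{prop:reach}(\ref{r1}) gives $|t|^2 + (1 - |F(t)|)^2 \geq 1$, so $|F(t)| \leq 1 - s$ by continuity. The singular values of $DF(t)$ are the tangents of the principal angles, whose cosines are at least $\cos\theta \geq s$. This gives the bounds on $DF$ and on the volume element $\prod_i(1 + \tan^2\theta_i)^{1/2}$.

Finally, let $w \in T_p$ be a unit vector and $\xi = w + DF(t)w$, so $|\xi| \leq 1/s$. The projection of $D^2F(t)(w, w) \in N_p$ to $N_y$ is $\II(\xi, \xi)$. This projection multiplies lengths by at least $s$, so $|D^2F(t)(w, w)| \leq 1/s^3$.
\end{proof}

The uniform measure on an $m$-ball is the projection of the uniform measure on an $(m+1)$-sphere. The Poincar\'e and concentration inequalities for spheres~\cite{Ledoux} therefore give the following.

\begin{lemma}\label{lem:concentration}
Let $t$ be uniform in an $m$-dimensional ball of radius at most $1$. A Lipschitz vector-valued map $\phi$ satisfies $\Var\phi(t) \leq \frac{1}{m}\EE\|D\phi(t)\|_\HS^2$. A real $L$-Lipschitz function $\phi$ satisfies $\PP\big(\phi(t) \geq \EE\phi + Lx\big) \leq e^{-mx^2/2}$ for all $x > 0$.
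\end{lemma}

We finish with our means of comparing two manifolds. A \df{section} of $\M$ is a continuous map $c\colon \M \to \U$ with $\pr \circ c = \mathrm{id}$.

\begin{lemma}\label{lem:sections}
Let $c$, $c'$ be sections of $\M$, $\M'$ with $c(\M) \subseteq \U'$ and $c'(\M') \subseteq \U$. Suppose that for every $p \in \M$ the segment from $c(p)$ to $c'(\pr'(c(p)))$ lies in $\U$, and likewise with the two manifolds exchanged. Then $\Phi = \pr \circ c'\colon \M' \to \M$ is a homotopy equivalence. If moreover $c'$ is smooth and $\Phi$ is a local diffeomorphism, then $\M$ and $\M'$ are ambient isotopic.
\end{lemma}

\begin{proof}
Applying $\pr$ to the segments gives a homotopy from the identity to $\Phi \circ (\pr' \circ c)$. The other composition is symmetric.

A local diffeomorphism of compact manifolds is a covering over each component it meets. If it is also a homotopy equivalence, it is a diffeomorphism. In that case $c'(\M')$ is the image of a smooth section of $\M'$ and of the smooth section $c' \circ \Phi^{-1}$ of $\M$. Scaling normal vectors gives isotopies from it to both manifolds, and the isotopy extension theorem applies.
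\end{proof}

The next corollary is in the spirit of~\cite{CLR}, where a sharper constant is obtained for hypersurfaces.

\begin{corollary}\label{cor:hausdorff}
Two $m$-dimensional manifolds at Hausdorff distance $\delta < 1/4$ are ambient isotopic.
\end{corollary}

\begin{proof}
Use the inclusions as sections. It remains to see that $\pr|_{\M'}$ is an immersion. Otherwise some unit vector $u$ is tangent to $\M'$ at a point $p'$ and normal to $\M$ at $p = \pr(p')$. The point $y = \exp_{p'}(u) \in \M'$ is within $1/2$ of $p' + u$, hence within $1/2 + \delta$ of $p + u$. Since $d(p + u, \M) = 1$, we get $d(y, \M) \geq 1/2 - \delta > \delta$, a contradiction.
\end{proof}

\section{Calculating Masses of Balls from the Sample}\label{sec:sample}

\begin{definition}
For $v \geq 1$ and $1 \leq k \leq m$, let $\cls(n, m, v, k)$ be the class of pairs $(\M, \mu)$ such that $\M \subseteq \RR^n$ is an $m$-dimensional manifold with volume at most $v\sigma_m$ and twist at most $k$, and $\mu$ is a probability measure on $\M$ whose density takes values in $[\ell, m\ell]$, where $\ell$ is its infimum.
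\end{definition}

The choice $k = m$ places no restriction on the twist. Since $\sigma_m \leq \Vol(\M) \leq v\sigma_m$ and $\sigma_m = (m + 1)\omega_{m+1} \leq 4m\omega_m$, every pair in the class satisfies
\begin{equation}\label{eq:density}
\frac{1}{mv} \leq \ell\sigma_m \leq 1, \qquad \ell\omega_m \geq \frac{1}{4m^2v}.
\end{equation}

Recall that $\gamma = 1/(40m)$. For $0 < q < 1$, we say that a measure $\mu$ \df{fits} the sample with precision $q$ if for all $z \in \RR^n$ and $r \leq 1$
\[\mu(B(z, r)) \leq 2\mu_N(B(z, r + \gamma)) + q, \qquad \mu_N(B(z, r)) \leq 2\mu(B(z, r + \gamma)) + q.\]
The margin $\gamma$ lets us remove the ambient dimension by a random projection, an idea used in~\cite{AV, NM}.

\begin{lemma}\label{lem:fit}
If $N \geq Cq^{-1}\big(m^2\log^2(2m/q) + \log(1/\beta)\big)$, then with probability at least $1 - \beta$ the sampling measure fits the sample with precision $q$.
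\end{lemma}

\begin{proof}
Put $s = q/5$. Let $G$ be a $D \times n$ matrix with independent centered Gaussian entries of variance $1/D$, where $D = \lceil C\gamma^{-2}\log(2/s) \rceil$. For each fixed vector, $G$ preserves its length up to a factor $1 \pm \gamma/4$ with probability at least $1 - s$~\cite{DG}. Hence the function $\phi_{z,r}(x) = \PP_G\big(|G(x - z)| \leq r + \gamma/2\big)$ satisfies
\begin{equation}\label{eq:sandwich}
\mathbf{1}_{B(z, r)} - s \leq \phi_{z,r} \leq \mathbf{1}_{B(z, r + \gamma)} + s.
\end{equation}

Let $Y_G \leq 1$ be the supremum of $\mu(A) - 2\mu_N(A)$ and $\mu_N(A) - 2\mu(A)$ over the preimages $A$ under $G$ of balls in $\RR^D$. These sets have VC-dimension at most $D + 1$. The relative deviation inequalities of Vapnik and Chervonenkis~\cite[Theorem~5.1]{BBL} say that, outside an event of probability at most $\beta_0 = 8(2N + 1)^{D+1}e^{-Ns/4}$, all such $A$ satisfy
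\[\mu(A) - \mu_N(A) \leq \sqrt{s\mu(A)}, \qquad \mu_N(A) - \mu(A) \leq \sqrt{s\mu_N(A)}.\]
These imply $Y_G \leq s$. By Fubini's theorem and Markov's inequality, the sample satisfies $\PP_G(Y_G > s) \leq s$ with probability at least $1 - \beta_0/s \geq 1 - \beta$.

For such a sample $\EE_G Y_G \leq 2s$. Therefore $\int\phi_{z,r}\,d\mu \leq 2\int\phi_{z,r}\,d\mu_N + 2s$ for all $z$ and $r$, and likewise with the measures exchanged. Together with~\eqref{eq:sandwich} this gives the claim.
\end{proof}

\begin{definition}
Two pairs $(\M, \mu)$ and $(\M', \mu')$ are \df{$q$-close} if for all $z$ and all $r \leq 1 - \gamma$
\[\mu(B(z, r)) \geq 6q \quad\Longrightarrow\quad \mu'(B(z, r + 2\gamma)) \geq \tfrac{1}{8}\mu(B(z, r)),\]
and likewise with the pairs exchanged.
\end{definition}

If $\mu$ and $\mu'$ fit the same sample, then $\mu(B(z, r)) \leq 4\mu'(B(z, r + 2\gamma)) + 3q$, so the pairs are $q$-close. It remains to find the largest possible $q$ for which $q$-close pairs have the same topology. This is a deterministic problem. The classical density argument gives an exponentially small value.

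\begin{proposition}\label{prop:classical}
For $q = 26^{-m}/(6mv)$, the manifolds of two $q$-close pairs in $\cls(n, m, v, m)$ are ambient isotopic.
\end{proposition}

\begin{proof}
For $p \in \M$, Lemma~\ref{lem:comparison} and~\eqref{eq:density} give $\mu(B(p, 1/8)) \geq (8\pi)^{-m}/(mv) \geq 6q$. Hence $d(p, \M') \leq 1/8 + 2\gamma < 1/5$. The same holds with the manifolds exchanged, so Corollary~\ref{cor:hausdorff} applies.
\end{proof}

\section{Manifolds of Small Volume}\label{sec:volume}

In this section we work in $\cls(n, m, v, m)$, put
\[\epsilon = \frac{\log(2mv)}{m}, \qquad h = 10^5\sqrt{\epsilon},\]
and assume $\epsilon \leq 10^{-14}$. Then $h \leq 1/100$, $m \geq 15$ and $\epsilon \geq 1/m$.

The idea is that a manifold with so little volume has to bend almost like the unit sphere in most directions. This creates heavy balls whose centers are at a known distance from the manifold. Two such centers, at different distances, point towards the manifold.

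For $p \in \M$ let $b(p, \theta) = \EE_u\exp_p(\theta u)$.

\begin{lemma}\label{lem:variance}
For $0 < \theta \leq \pi/2$ we have $\EE_u|\exp_p(\theta u) - b(p, \theta)|^2 \leq (1 + 9\epsilon)\sin^2\theta$.
\end{lemma}

\begin{proof}
Write the squared singular values of $J(\theta, u)$ as $x_i\sin^2\theta$. By Lemma~\ref{lem:comparison} we have $1 \leq x_i \leq 11$, so $x_i - 1 \leq 4.2\log x_i$. The same lemma and Jensen's inequality give $\EE_u\sum_i\log x_i \leq 2\log(2v)$. By the Poincar\'e inequality on the unit sphere of $T_p$, the variance is at most
\[\frac{\EE_u\|J\|_\HS^2}{m - 1} \leq \Big(1 + \frac{8.4\log(2v)}{m - 1}\Big)\sin^2\theta \leq (1 + 9\epsilon)\sin^2\theta. \qedhere\]
\end{proof}

For $\lambda \in \{h, 2h\}$, call $z$ a \df{$\lambda$-center} of $\mu$ if
\[\mu\big(B(z, \sqrt{1 - \lambda^2 + 14\epsilon})\big) \geq (1 - \lambda^2)^{m/2}e^{-6\epsilon m}.\]
Set $q = \frac{1}{6}(1 - 4h^2)^{m/2}e^{-5\epsilon m}$. Since $e^{\epsilon m} = 2mv$, we have $q \geq (2mv)^{-C}$.

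\begin{lemma}\label{lem:centers-exist}
Let $(\M, \mu)$ and $(\M', \mu')$ be $q$-close, and let $p \in \M$. Then $z = b(p, \arccos\lambda)$ is a $\lambda$-center of both $\mu$ and $\mu'$.
\end{lemma}

\begin{proof}
Let $\theta = \arccos\lambda$. By Lemma~\ref{lem:variance} and Markov's inequality, the directions $u$ with $|\exp_p(\theta u) - z|^2 \leq 1 - \lambda^2 + 10\epsilon$ have probability at least $\epsilon$. For these $u$ and for $\theta - \epsilon \leq t \leq \theta$, the point $\exp_p(tu)$ lies in $B = B(z, \sqrt{1 - \lambda^2 + 13\epsilon})$.

We have $\sigma_{m-1} \geq \sigma_m/\pi$, $\sin(\theta - \epsilon) \geq e^{-2\epsilon}\sin\theta$ and $\epsilon^2/\pi \geq (2m)^{-2} \geq e^{-2\epsilon m}$. Lemma~\ref{lem:comparison} and~\eqref{eq:density} now give
\[\mu(B) \geq \ell\sigma_{m-1}\,\epsilon^2\sin^{m-1}(\theta - \epsilon) \geq (1 - \lambda^2)^{m/2}e^{-5\epsilon m} \geq 6q.\]
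Passing to $\mu'$ divides the mass by at most $8 \leq e^{\epsilon m}$ and increases the squared radius by less than $\epsilon$.
\end{proof}

\begin{lemma}\label{lem:centers-depth}
Every $\lambda$-center $z$ of $\mu$ satisfies $|d(z, \M) - (1 - \lambda)| \leq 15\sqrt{\epsilon}$.
\end{lemma}

\begin{proof}
Put $j = \sqrt{\lambda^2 - 14\epsilon}$, $g = 1 - d(z, \M)$ and $x = (g^2 + j^2)/(2g)$. By Lemma~\ref{lem:ball}, the part of $\M$ in the ball lies in a geodesic ball of radius $\arccos x$. By Lemma~\ref{lem:comparison} and~\eqref{eq:density}, its mass is at most $mv(1 - x^2)^{m/2}$. Hence $1 - x^2 \geq (1 - \lambda^2)e^{-14\epsilon}$, so $x^2 \leq j^2 + 28\epsilon$. On the other hand
\[x^2 - j^2 = \Big(\frac{g^2 - j^2}{2g}\Big)^2 \geq \frac{(g - j)^2}{4}.\]
Thus $|g - j| \leq 11\sqrt{\epsilon}$. Finally, $|j - \lambda| \leq 4\sqrt{\epsilon}$.
\end{proof}

\begin{proposition}\label{prop:volume}
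The manifolds of two $q$-close pairs are ambient isotopic.
\end{proposition}

\begin{proof}
For $p \in \M$ let $z_1 = b(p, \arccos h)$ and $z_2 = b(p, \arccos 2h)$. Write $z_2 - z_1 = s\xi$ with $|\xi| = 1$ and $s \geq 0$. Geodesics have unit speed, so $s \leq \arcsin 2h - \arcsin h \leq h + 4h^3$.

Let $y = \pr(z_2)$ and write $y - z_2 = D\eta$ with $|\eta| = 1$. The two preceding lemmas give
\[|D - (1 - 2h)| \leq 15\sqrt{\epsilon}, \qquad |y - z_1| \geq d(z_1, \M) \geq 1 - h - 15\sqrt{\epsilon}.\]
In particular $s \geq h/2$, $D \geq 1/2$ and $s + D \leq 1$. The triangle $z_1z_2y$ is therefore almost degenerate:
\[sD|\xi - \eta|^2 = (s + D)^2 - |y - z_1|^2 \leq 2\big(4h^3 + 30\sqrt{\epsilon}\big).\]
Hence $|\xi - \eta|^2 \leq 32h^2 + 240\sqrt{\epsilon}/h \leq 0.0056$, so $|\xi - \eta| \leq 0.075$.

The points $z_1$ and $z_2$ are also centers of $\mu'$. The same estimates therefore hold for $y' = \pr'(z_2)$, with the same $\xi$, and so $|y - y'| \leq 30\sqrt{\epsilon} + 0.15 < 1/5$.

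It remains to see that every point of $\M$ occurs as $y$. For $\theta \leq \arccos 2h$, the variance in Lemma~\ref{lem:variance} is less than $1$, so $b(p, \theta) \in \U$. Hence $\pr(b(p, \theta))$ is a homotopy from the identity to $p \mapsto y$. This map has degree one modulo $2$ on each component, so it is onto. By symmetry the Hausdorff distance between $\M$ and $\M'$ is at most $1/5$, and Corollary~\ref{cor:hausdorff} applies.
\end{proof}

\section{Construction of the Isotopy}\label{sec:isotopy}

We now allow any volume and work in $\cls(n, m, v, k)$. Define $h$, $r$ and $a$ by
\[h^{12} = 4 \cdot 10^{10}\,\frac{k}{m}, \qquad r = \sqrt{1 - h^2}, \qquad a = 10^{-5}h^5, \qquad \text{so that} \qquad a^2 = \frac{4k}{mh^2}.\]
In this section we assume $h \leq 1/10$. Then $m \geq 4 \cdot 10^{22}$, and so
\begin{equation}\label{eq:ma}
ma^2 = 4k/h^2 \geq 4\big(m/(4 \cdot 10^{10})\big)^{1/6} \geq \log(8m^2).
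\end{equation}
We set $q = r^m/(24m^3v)$.

This time we do not try to locate $\M$ itself. In Subsection~\ref{sub:means} we average it at scale $r$, which gives a smooth section. Subsection~\ref{sub:heavy} shows that the centers of heavy balls locate this section very accurately. In Subsection~\ref{sub:isotopy} we conclude that the averaged copy of $\M'$ is also a section of $\M$.

Throughout, $F$ is the map of Lemma~\ref{lem:graph}. We use it only where $1 - |t|^2 \geq h^2/4$. There
\begin{equation}\label{eq:F}
\|DF\| \leq 2/h, \qquad \|D^2F\| \leq 8/h^3, \qquad \|DF\|_\HS^2 \leq ma^2,
\end{equation}
and the volume element is at most $e^{ma^2}$. By Lemma~\ref{lem:concentration}, $\Var F \leq a^2$ on every ball in this region.

\subsection{The Local Means}\label{sub:means}

Let $t$ be uniform in the ball of radius $r$ about the origin of $T_p$. For $t_0 \in T_p$ with $|t_0| \leq h^2/4$ define
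\[c(p, t_0) = p + t_0 + \EE F(t_0 + t), \qquad c(p) = c(p, 0), \qquad L_p = \EE\,DF(t).\]
The estimates~\eqref{eq:F} apply because $(r + h^2/4)^2 \leq 1 - h^2/4$. The vector $c(p) - p$ is normal and has length at most $1 - h$, so $c$ is a section. It is smooth by the implicit function theorem. Taylor's theorem gives
\begin{equation}\label{eq:taylor}
\big|c(p, t_0) - c(p) - (t_0 + L_pt_0)\big| \leq 4|t_0|^2/h^3.
\end{equation}

The next lemma says that the tangent space of $c(\M)$ is close to the graph of $L_p$.

\begin{lemma}\label{lem:derivative}
For every non-zero $u \in T_p$ we have $Dc(u) = w + L_pw + \xi$, where $w \in T_p$ is non-zero, $\xi \in N_p$ and $|\xi| \leq 2a|w|/h^2$.
\end{lemma}

\begin{proof}
For $\nu \in N_p$ define $A_\nu\colon T_p \to T_p$ by $\spr{A_\nu u}{w} = \spr{\II(u, w)}{\nu}$, so that $\|A_\nu\| \leq |\nu|$. Take a curve $p(s)$ through $p$ with velocity $u$, and let $E(s)\colon T_p \to T_{p(s)}$ be parallel transport. Let $y(s, t)$ be the point of the graph at $p(s)$ lying over $E(s)t$. Then $c(p(s)) = \EE\,y(s, t)$, and
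\[\spr{y(s, t) - p(s)}{E(s)w} = \spr{t}{w} \qquad \text{for all } w \in T_p.\]
Differentiate at $s = 0$, using $\dot{E}w = \II(u, w)$. We find that the $T_p$-component of $\dot{y}$ is $u - A_{F(t)}u$. As $\dot{y}$ is tangent to the graph,
\[\dot{y} = (I + DF(t))(u - A_{F(t)}u).\]
Put $\nu = \EE F(t)$ and $w = u - A_\nu u$, so $|w| \geq h|u|$. Averaging over $t$ gives the claimed formula with $\xi = -\EE\big[DF(t)A_{F(t) - \nu}u\big]$. Its length is at most $(2/h)\,a|u| \leq 2a|w|/h^2$.
\end{proof}

\subsection{The Heavy Balls}\label{sub:heavy}

In the following three lemmas $\alpha$ is any number with $a \leq \alpha \leq h/4$, and $R = \sqrt{r^2 + 4\alpha^2}$. Note that $1 - R^2 \geq h^2/4$, $R - r \leq 2\alpha$ and $(R/r)^m \leq e^{4m\alpha^2}$.

\begin{lemma}\label{lem:heavy-exist}
If $|z - c(p, t_0)| \leq \alpha$, then $\Vol\big(\M \cap B(z, \sqrt{r^2 + 3\alpha^2})\big) \geq \omega_mr^m/m$.
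\end{lemma}

\begin{proof}
The random point $Y = p + t_0 + t + F(t_0 + t)$ has mean $c(p, t_0)$ and variance at most $r^2 + a^2$. Hence $\EE|Y - z|^2 \leq r^2 + 2\alpha^2$. By Markov's inequality, $Y$ lies in the given ball with probability at least $\alpha^2 \geq 1/m$. The volume element is at least $1$.
\end{proof}

\begin{lemma}\label{lem:heavy-locate}
If $\Vol(\M \cap B(z, R)) \geq \omega_mr^me^{-8m\alpha^2}$, then $z \in \U$ and $|z - c(\pr(z))| \leq 20\alpha/h$.
\end{lemma}

\begin{proof}
The ball meets $\M$, so $z = p + \nu$ with $p = \pr(z)$. By Lemma~\ref{lem:graph}, the set of $t$ with $|t|^2 + |F(t) - \nu|^2 \leq R^2$ has Lebesgue measure at least $\omega_mr^me^{-9m\alpha^2}$. Remove from it the ball of radius $re^{-10\alpha^2}$ about the origin. Since $m\alpha^2 \geq 1$, the remaining set $S$ has measure at least $\omega_mr^me^{-10m\alpha^2}$. On $S$ we have
\[|F(t) - \nu|^2 \leq R^2 - r^2e^{-20\alpha^2} \leq 25\alpha^2.\]

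Now take $t$ uniform in the ball of radius $R$, and let $\bar{F}$ be the mean of $F$ on this ball. Then $\PP(S) \geq e^{-14m\alpha^2}$. The function $|F - \bar{F}|$ is $(2/h)$-Lipschitz and has mean at most $a$. Lemma~\ref{lem:concentration} with $x = 6\alpha$ gives
\[\PP\big(|F(t) - \bar{F}| \geq a + 12\alpha/h\big) \leq e^{-18m\alpha^2} < \PP(S).\]
So some point of $S$ lies outside this event, and $|\nu - \bar{F}| \leq 6\alpha + 12\alpha/h$. Scaling the ball of radius $R$ to radius $r$ shows that $\bar{F}$ differs from $c(p) - p$ by at most $(2/h)(R - r) \leq 4\alpha/h$. The sum of the two errors is at most $20\alpha/h$.
\end{proof}

\begin{lemma}\label{lem:transfer}
Let $(\M, \mu)$ and $(\M', \mu')$ be $q$-close. If $|z - c(p, t_0)| \leq \alpha$, then $z \in \U'$ and $|z - c'(\pr'(z))| \leq 20\alpha/h$. The same holds with the pairs exchanged.
\end{lemma}

\begin{proof}
By~\eqref{eq:density}, the ball of Lemma~\ref{lem:heavy-exist} has $\mu$-mass at least $\ell\omega_mr^m/m \geq 6q$. Since $\gamma \leq \alpha^2/40$, enlarging it by $2\gamma$ keeps it inside $B(z, R)$. The density of $\mu'$ is at most $m\ell'$, so by~\eqref{eq:ma}
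\begin{equation}\label{eq:transfer}
\Vol(\M' \cap B(z, R)) \geq \frac{\ell}{\ell'} \cdot \frac{\omega_mr^m}{8m^2} \geq \frac{\ell}{\ell'}\,\omega_mr^me^{-ma^2}.
\end{equation}
Apply this first with $z = c(p)$ and $\alpha = a$. By Lemma~\ref{lem:graph}, the left side is then at most $\omega_mR^me^{ma^2} \leq \omega_mr^me^{5ma^2}$. Hence $\ell/\ell' \leq e^{6ma^2}$, and by symmetry $\ell/\ell' \geq e^{-6ma^2}$. For general $z$ and $\alpha$, inequality~\eqref{eq:transfer} now gives the hypothesis of Lemma~\ref{lem:heavy-locate} for $\M'$.
\end{proof}

\subsection{The Isotopy}\label{sub:isotopy}

\begin{proposition}\label{prop:twist}
The manifolds of two $q$-close pairs are ambient isotopic.
\end{proposition}

\begin{proof}
We verify the hypotheses of Lemma~\ref{lem:sections}. Lemma~\ref{lem:transfer} with $\alpha = a$ shows that $c(p) \in \U'$, and that the segment from $c(p)$ to $c'(\pr'(c(p)))$ has length at most $20a/h < h$. Since $|c(p) - p| \leq 1 - h$, this segment lies in $\U$. The same holds with the manifolds exchanged.

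Suppose that the derivative of $\Phi = \pr \circ c'$ at $p' \in \M'$ kills a non-zero vector $u$, and let $p = \Phi(p')$. Then $\zeta = Dc'(u)$ is normal to $\M$ at $p$. By Lemma~\ref{lem:derivative}, after rescaling $u$ we have
\[\zeta = w + L'_{p'}w + \xi, \qquad |w| = 1, \qquad |\xi| \leq 2a/h^2.\]
The last two summands are orthogonal to $w$, so $1 \leq |\zeta| \leq 4/h$.

Put $x = h^4/160$ and $z = c'(p') + x\zeta$. By Lemma~\ref{lem:transfer},
\begin{equation}\label{eq:first}
|c'(p') - c(p)| \leq 20a/h.
\end{equation}
The vector $z - p$ is normal to $\M$ at $p$ and has length at most $1 - h + 20a/h + 4x/h < 1$. Hence $\pr(z) = p$. On the other hand, \eqref{eq:taylor} shows that $z$ is within
\[x|\xi| + 4x^2/h^3 \leq a + 4x^2/h^3 =: \alpha\]
of $c'(p', xw)$. Since $\alpha \leq h/4$, Lemma~\ref{lem:transfer} gives $|z - c(p)| \leq 20\alpha/h$. Combining this with~\eqref{eq:first},
\[x \leq |z - c'(p')| \leq \frac{40a}{h} + \frac{80x^2}{h^4} = \frac{40a}{h} + \frac{x}{2}.\]
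Thus $x \leq 80a/h = h^4/1250$, which is false. So $\Phi$ is a local diffeomorphism.
\end{proof}

\section{Hypersurfaces}\label{sec:hyper}

Let $n = m + 1$ and $m \geq 10$. Normal spaces are now lines, and a connectedness argument can take the place of concentration. This lets us bring the radius within $O(1/m)$ of the reach.

Put $R_i = \sqrt{1 - (5 - i)/m}$ for $0 \leq i \leq 4$, and $\delta = 1/(2\sqrt{m})$. Then $R_i^m \geq e^{-5}$ and $R_i + 2\gamma \leq R_{i+1}$. Choosing a unit normal $\eta$ at $p$, we regard $F$ as a real function. For $|t| \leq R_4$ it satisfies $|F| \leq 1$ and $\|DF\| \leq \sqrt{m}$, so the volume element is at most $\sqrt{m + 1}$.

\begin{lemma}\label{lem:between}
Let $i \leq 3$ and $\nu \in \RR$, and let $t$ be uniform in the ball of radius $R_i$ in $T_p$. If both $\PP(F \leq \nu + \delta)$ and $\PP(F \geq \nu - \delta)$ are at least $\rho$, then
\[\Vol\big(\M \cap B(p + \nu\eta, R_{i+1})\big) \gtrsim \rho\,\omega_m/m.\]
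\end{lemma}

\begin{proof}
The graph over $\{|F - \nu| < 2\delta\}$ lies in the ball, so it suffices to show that this set has probability $P \geq \rho/m$. We may assume $P < \rho/2$. Let $\phi$ be $F - \nu$, truncated to $[-2\delta, 2\delta]$. It takes each of the values $\pm 2\delta$ with probability at least $\rho/2$, so $\Var\phi \geq 4\rho\delta^2 = \rho/m$. Lemma~\ref{lem:concentration} gives $\Var\phi \leq \frac{1}{m} \cdot mP = P$.
\end{proof}

\begin{proposition}\label{prop:hyper}
For $q = 1/(Cm^9v)$, the manifolds of two $q$-close pairs in $\cls(m + 1, m, v, 1)$ are homotopy equivalent.
\end{proposition}

\begin{proof}
By~\eqref{eq:density}, a set of volume $\gtrsim m^{-7}\omega_m$ has mass $\gtrsim m^{-9}/v$. For $C$ large enough, closeness therefore applies to all the balls below.

Define the section $c(p) = p + \bar{F}\eta$, where $\bar{F}$ is the mean of $F$ over the ball of radius $R_0$. It does not depend on the sign of $\eta$. Since $|F| \leq 1$, Markov's inequality shows that Lemma~\ref{lem:between} applies with $\nu = \bar{F}$ and $\rho = \delta/3$. Thus
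\begin{equation}\label{eq:hyper}
\Vol\big(\M \cap B(c(p), R_1)\big) \gtrsim m^{-3/2}\omega_m.
\end{equation}
By closeness, $\Vol\big(\M' \cap B(c(p), R_2)\big) \gtrsim (\ell/\ell')\,m^{-5/2}\omega_m$. This volume is at most $\sqrt{m + 1}\,\omega_m$, so $\ell \lesssim m^3\ell'$. By symmetry $\ell' \lesssim m^3\ell$, and therefore
\begin{equation}\label{eq:hyper2}
\Vol\big(\M' \cap B(c(p), R_2)\big) \gtrsim m^{-11/2}\omega_m.
\end{equation}
In particular $c(p) \in \U'$.

Let $p' = \pr'(c(p))$. Write $c(p) = p' + \nu_0\eta'$ and $c'(p') = p' + \nu_1\eta'$, with the unit normal $\eta'$ chosen so that $\nu_0 \leq \nu_1$. Let $F'$ be the graph function of $\M'$ at $p'$, let $t$ be uniform in the ball of radius $R_2$, and put
\[K_\nu = \{t \mid |t|^2 + (F'(t) - \nu)^2 \leq R_2^2\}.\]
By~\eqref{eq:hyper2}, and by~\eqref{eq:hyper} for $\M'$, both $K_{\nu_0}$ and $K_{\nu_1}$ have probability at least some $\rho \gtrsim m^{-6}$.

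Let $\nu_0 \leq \nu \leq \nu_1$. Then
\[K_{\nu_0} \subseteq K_\nu \cup \{F' \leq \nu\}, \qquad K_{\nu_1} \subseteq K_\nu \cup \{F' \geq \nu\}.\]
So either $\PP(K_\nu) \geq \rho/2$, or Lemma~\ref{lem:between} applies with $\rho/2$. In both cases $B(p' + \nu\eta', R_3)$ meets $\M'$ in volume $\gtrsim m^{-7}\omega_m$. By closeness $B(p' + \nu\eta', R_4)$ meets $\M$. Hence the segment from $c(p)$ to $c'(p')$ lies in $\U$. The argument is symmetric, so Lemma~\ref{lem:sections} applies.
\end{proof}

\section{Main Theorem}\label{sec:main}

We say that $N$ points \df{determine} the isotopy type (resp.\ homotopy type) in a class with confidence $1 - \beta$ if there is a rule assigning a manifold to each sample, with the following property. For every $(\M, \mu)$ in the class, with probability at least $1 - \beta$ over $N$ independent points from $\mu$, the output is ambient isotopic (resp.\ homotopy equivalent) to $\M$. The rule may depend on the class, but not on the pair.

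\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that for all $n > m \geq 1$, $v \geq 1$, $1 \leq k \leq m$ and $0 < \beta < 1$, with confidence $1 - \beta$, $N$ points determine
\begin{enumerate}
\item the isotopy type in $\cls(n, m, v, m)$, if $N \geq (2mv)^C\log(2/\beta)$;
\item the isotopy type in $\cls(n, m, v, k)$, if $N \geq v\exp(Ck^{1/6}m^{5/6})\big(\log^2(2v) + \log(1/\beta)\big)$;
\item the homotopy type in $\cls(m + 1, m, v, 1)$, if $N \geq Cvm^{11}\big(\log^2(2mv) + \log(1/\beta)\big)$.
\end{enumerate}
In particular, in each case they determine the homology.
\end{theorem}

\begin{proof}
The rule outputs the manifold of any pair in the class which fits the sample with precision $q$, and an arbitrary manifold if there is no such pair. By Lemma~\ref{lem:fit}, if
\[N \geq Cq^{-1}\big(m^2\log^2(2m/q) + \log(1/\beta)\big),\]
then with probability at least $1 - \beta$ the true pair fits, and so is $q$-close to the chosen pair. It remains to choose $q$.
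\begin{enumerate}
\item If $\log(2mv) \leq 10^{-14}m$, use Proposition~\ref{prop:volume}. Otherwise $26^m \leq (2mv)^C$, and we use Proposition~\ref{prop:classical}. In both cases $1/q \leq (2mv)^C$.
\item If the number $h$ of Section~\ref{sec:isotopy} is at most $1/10$, use Proposition~\ref{prop:twist}, noting that $r^{-m} \leq e^{mh^2}$ and $mh^2 \lesssim k^{1/6}m^{5/6}$. Otherwise $m \lesssim k$, and we use Proposition~\ref{prop:classical}. In both cases $1/q \leq v\exp(Ck^{1/6}m^{5/6})$, and the exponential absorbs all powers of $m$.
\item Use Proposition~\ref{prop:hyper} if $m \geq 10$, and Proposition~\ref{prop:classical} otherwise. In both cases $1/q \lesssim m^9v$. \qedhere
\end{enumerate}
\end{proof}

The factor $v$ cannot be improved. The argument is the standard two-point method; compare~\cite{Bala}.

\begin{proposition}\label{prop:lower}
Let $v \geq 2$ and $\beta < 1/4$. If $N$ points determine the homotopy type in $\cls(n, m, v, 1)$ with confidence $1 - \beta$, then $N > v/4$.
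\end{proposition}

\begin{proof}
Let $\M_0$ be the union of $s = \lfloor v \rfloor$ unit spheres in $\RR^{m+1} \subseteq \RR^n$ with centers at least $4$ apart, and obtain $\M_1$ by deleting one of them. With their uniform measures, both belong to the class. The total variation distance between the laws of the two samples is at most $N/s$. The two error probabilities of any rule therefore add up to at least $1 - N/s$. Hence $N > s/2 \geq v/4$.
\end{proof}

\section{Discussion}\label{sec:discussion}

The density conditions of~\cite{NSW}, \cite{Attali} and~\cite{KL} exceed the lower bound of Proposition~\ref{prop:lower} by factors of at least $2.63^m$, $1.78^m$ and $1.23^m$, already on unions of spheres. Theorem~\ref{thm:main} replaces these factors, up to logarithms, by a polynomial for hypersurfaces and by $e^{o(m)}$ for twist $o(m)$. In high dimensions the Hausdorff distance is thus a poor measure of how much a random sample knows about the topology.

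The main question left open is whether $v e^{o(m)}$ points, or even $v m^{O(1)}$ points, suffice up to logarithms for all manifolds. When the twist is comparable to $m$, the volume element of the graph in Lemma~\ref{lem:graph} can vary exponentially, and the proof of Lemma~\ref{lem:heavy-locate} fails. For such manifolds we have only the first part of the theorem, which improves on the density argument when $\log v$ is small compared to $m$.

Our results concern the growth rate in $m$. The constants were chosen to keep the proofs short and are very large, so in the dimensions of present computations the explicit bounds of~\cite{Attali, KL} remain the better ones. Our rule also searches over all manifolds, whereas those papers produce a simplicial complex. It would be valuable to compute the homology efficiently from a sample of the size given here, perhaps from the regions covered by many balls of radius close to the reach.

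Finally, we assumed that the points lie exactly on the manifold, and we used an upper bound on the density as well as a lower one. We do not know how much noise the theorem tolerates, or whether the lower bound on the density is enough by itself.

\begin{thebibliography}{99}

\bibitem{AL} E.~Aamari and C.~Levrard. Stability and minimax optimality of tangential Delaunay complexes for manifold reconstruction. \emph{Discrete Comput. Geom.} 59, 2018.

\bibitem{AV} R.~Arriaga and S.~Vempala. An algorithmic theory of learning: robust concepts and random projection. \emph{Machine Learning} 63, 2006.

\bibitem{Attali} D.~Attali, H.~Dal Poz Kou\v{r}imsk\'a, C.~Fillmore, I.~Ghosh, A.~Lieutier, E.~Stephenson and M.~Wintraecken. Tight bounds for the learning of homotopy \`a la Niyogi, Smale, and Weinberger for subsets of Euclidean spaces and of Riemannian manifolds. In \emph{Proc. SoCG}, 2024. arXiv:2206.10485.

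\bibitem{Bala} S.~Balakrishnan, A.~Rinaldo, D.~Sheehy, A.~Singh and L.~Wasserman. Minimax rates for homology inference. In \emph{Proc. AISTATS}, 2012.

\bibitem{BG} J.-D.~Boissonnat and A.~Ghosh. Manifold reconstruction using tangential Delaunay complexes. \emph{Discrete Comput. Geom.} 51, 2014.

\bibitem{BLW} J.-D.~Boissonnat, A.~Lieutier and M.~Wintraecken. The reach, metric distortion, geodesic convexity and the variation of tangent spaces. \emph{J. Appl. Comput. Topol.} 3, 2019.

\bibitem{BBL} S.~Boucheron, O.~Bousquet and G.~Lugosi. Theory of classification: a survey of some recent advances. \emph{ESAIM Probab. Stat.} 9, 2005.

\bibitem{Chavel} I.~Chavel. \emph{Riemannian Geometry: A Modern Introduction}. Second edition, Cambridge University Press, 2006.

\bibitem{CCM} F.~Chazal, D.~Cohen-Steiner and Q.~M\'erigot. Geometric inference for probability measures. \emph{Found. Comput. Math.} 11, 2011.

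\bibitem{CLR} F.~Chazal, A.~Lieutier and J.~Rossignac. Normal-map between normal-compatible manifolds. \emph{Internat. J. Comput. Geom. Appl.} 17, 2007.

\bibitem{DG} S.~Dasgupta and A.~Gupta. An elementary proof of a theorem of Johnson and Lindenstrauss. \emph{Random Structures Algorithms} 22, 2003.

\bibitem{Federer} H.~Federer. Curvature measures. \emph{Trans. Amer. Math. Soc.} 93, 1959.

\bibitem{KL} S.~Kali\v{s}nik and D.~Le\v{s}nik. Finding the homology of manifolds using ellipsoids. arXiv:2006.09194, 2020.

\bibitem{Ledoux} M.~Ledoux. \emph{The Concentration of Measure Phenomenon}. American Mathematical Society, 2001.

\bibitem{MBO} B.~Merriman, J.~Bence and S.~Osher. Diffusion generated motion by mean curvature. UCLA CAM Report 92-18, 1992.

\bibitem{NM} H.~Narayanan and S.~Mitter. Sample complexity of testing the manifold hypothesis. In \emph{Advances in Neural Information Processing Systems} 23, 2010.

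\bibitem{NSW} P.~Niyogi, S.~Smale and S.~Weinberger. Finding the homology of submanifolds with high confidence from random samples. \emph{Discrete Comput. Geom.} 39, 2008.

\end{thebibliography}

\end{document}
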